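\documentclass[a4paper,fleqn]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,tabularx}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\polyL}{\mathsf{polyL}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\OPT}{OPT}

\title{Approximating Directed Multicommodity Flows Is Inherently Sequential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Explicit fractional packing problems can be approximated in polylogarithmic parallel time. It has been open whether this extends to multicommodity flows in directed networks, whose packing formulation has exponentially many variables. We show that it does not, unless every problem in $\PP$ can be solved in polylogarithmic space, which would imply $\mathsf{PSPACE}=\mathsf{EXP}$. The result holds for acyclic networks of size $N$ with unit capacities and demands, and for the approximation ratio $2^{\log^{1-\delta}N}$ with any fixed $\delta\in(0,1)$. It extends to congestion minimization, to traffic equilibria with linear latencies, and to hop-bounded flows in undirected networks. The proof can be phrased in the formulation of flows as packing problems over polyhedral cones due to Holzhauser and Krumke: we place the evaluation of a circuit inside the cone, where it is not affected by approximation. For flows on paths with at most $h$ arcs, the same framework gives an approximation scheme of depth $h\cdot\polylog N$. We show that the exponent of $h$ cannot be lowered without a polynomial parallel speed-up for all circuits.
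\end{abstract}

\section{Introduction}

A multicommodity flow connects many source-sink pairs through one capacitated network. Maximizing such a flow is a standard example of a fractional packing problem, and fast sequential approximation schemes are known for it \cite{GK,Fleischer,Madry,CGS}. Holzhauser and Krumke \cite{HK} put the scheme of Garg and K\"onemann \cite{GK} into a general form. They consider problems
\begin{equation}\label{eq:cone}
\max\{c^Tx : Ax\le b,\ x\in C\},
\end{equation}
where $A$ is non-negative and the cone $C$ has a possibly exponential number of non-negative generators. Their central idea is to move all structural constraints, such as flow conservation, into the cone. These constraints are then satisfied exactly by an oracle, and only the packing constraints are subject to approximation.

Much less is known about parallel algorithms. Luby and Nisan \cite{LN} showed in 1993 that explicit packing problems can be approximated in $\NC$ (see \cite{Young,DK} for later improvements). Their number of iterations depends on the logarithm of the number of variables, which is polynomial for a path formulation. Young \cite{Young} asked whether a polylogarithmic number of iterations is possible with exponentially many variables. For a single commodity, there is a randomized $\NC$ approximation scheme \cite{SS}. For undirected networks, Haeupler et al.\ \cite{HJLSW} approximate minimum cost multicommodity flows in depth $N^{o(1)}$. For directed networks, the distributed algorithm of Awerbuch, Khandekar, and Rao \cite{AKR} needs a number of rounds that is essentially linear in the maximum number $h$ of arcs on a flow path.

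The known negative results do not explain this gap. Exact maximum flow is $\PP$-complete \cite{GSS}, and so is approximating the minimum cost of an exactly maximum flow \cite{SW}. Computing two-commodity flows to high accuracy is as hard as linear programming \cite{Itai,DKZ}. All of these reductions break down if the capacities may be exceeded by a constant factor. Lower bounds for parallel convex optimization such as \cite{Nemirovski} concern functions hidden in an oracle, and do not apply to an explicitly given network.

In this paper, we resolve the question for directed multicommodity flows. Let $\polyL$ be the class of languages decidable in polylogarithmic space. We prove that these flows can be approximated within $2^{\log^{1-\delta}N}$ in polylogarithmic space \emph{if and only if} $\PP\subseteq\polyL$. Barring this collapse, there is no $\NC$ approximation algorithm. For the same reason, Young's question has a negative answer for algorithms whose iterations take polylogarithmic depth. The result has the following features:
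\begin{itemize}
\item It applies to estimating the optimal value. The algorithm is not required to output a flow.
\item Both sides of the gap are integral. Either all commodities can be routed on node-disjoint paths, or all of them can be disconnected by deleting very few arcs.
\item It determines the dependence of the depth on $h$, provided that general circuits have no polynomial parallel speed-up.
\end{itemize}
Our reduction has quasi-polynomial size. This is why the hypothesis is $\PP\not\subseteq\polyL$ and not the weaker $\PP\ne\NC$.

The proof can be phrased in the formulation of \cite{HK}. We build a cone whose generators are the runs of many small nondeterministic programs. Each program stores only a private fingerprint of the state of a circuit. To read a value, it guesses the value and occupies one resource for every alternative that it rejects. Rejecting a wrong value takes a resource that no other correct run needs. Rejecting the right value takes a resource that is the same for a large group of programs. Hence, few programs can ever make a wrong guess, even if the capacities are exceeded by a large factor.

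Several ingredients are borrowed. Unfolding a fingerprint one coordinate at a time is modeled on the sum-check protocol \cite{LFKN} and its use for circuits \cite{GKR}. The fingerprints within one group are shares of a linear function in the sense of Shamir \cite{Shamir}. To keep commodities apart, we use a labeling scheme of the kind used by Chuzhoy and Khanna \cite{CK}, with directions in convex position as in Hesse \cite{Hesse}.

Section~\ref{sec:pre} collects the required background. Section~\ref{sec:cones} defines the cones that we use, and Section~\ref{sec:reduction} encodes a circuit in such a cone. Section~\ref{sec:networks} converts the resulting packing problem into an ordinary network. The consequences, which are listed in Table~\ref{tab:results}, are derived in Section~\ref{sec:apps}.

\begin{table}[ht]
\small\renewcommand{\arraystretch}{1.4}
\begin{tabularx}{\textwidth}{|X|X|X|}\hline
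\textbf{Problem} & \textbf{Known} & \textbf{This paper}\\\hline
Directed maximum multicommodity flow, fractional multicut, concurrent flow & Sequential approximation schemes \cite{GK,Madry,CGS} & Hard (Theorem~\ref{thm:main})\\\hline
Directed congestion minimization & Sequential ratio $\OO(\log N/\log\log N)$ \cite{RT} & Hard (Theorem~\ref{thm:congestion})\\\hline
Traffic equilibria with latency $f^{q-1}$ & Shortest paths, and thus in $\NC$, for $q=1$ & Hard for each fixed $q>1$ (Theorem~\ref{thm:traffic})\\\hline
Undirected multicommodity flow & Depth $N^{o(1)}$ without a hop bound \cite{HJLSW} & Hard with a hop bound (Theorem~\ref{thm:undirected})\\\hline
Maximum multicommodity flow on paths with at most $h$ arcs & $h\cdot\polylog N$ distributed rounds \cite{AKR} & Depth $h\cdot\polylog N$, conditionally optimal in $h$ (Theorems~\ref{thm:upper} and~\ref{thm:hlower})\\\hline
\end{tabularx}
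\caption{Overview of the results. ``Hard'' means that a $2^{\log^{1-\delta}N}$-approximation in polylogarithmic depth or space, for some fixed $\delta\in(0,1)$, implies $\PP\subseteq\polyL$.}
\label{tab:results}
\end{table}

\section{Preliminaries}\label{sec:pre}

\subsection{Flows and Approximation}

A \emph{network} is a directed graph with arc capacities and a list of \emph{commodities}. Each commodity has a source, a different sink, and a demand. The \emph{size} $N$ is the total number of nodes, arcs, and commodities. A flow assigns non-negative values to paths that join the source of a commodity to its sink. It is feasible if the total flow $f_e$ on each arc $e$ is at most its capacity. The \emph{maximum multicommodity flow problem} maximizes the total value of a feasible flow and ignores the demands. The \emph{maximum concurrent flow problem} maximizes the common fraction of all demands that can be routed feasibly.

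An \emph{$\alpha$-approximation} outputs a number between $\OPT/\alpha$ and $\alpha\cdot\OPT$. All logarithms written as $\log$ are binary.

\subsection{Parallel Time and the Circuit Value Problem}

We measure parallel time by the depth of uniform Boolean circuits with bounded fan-in. By Borodin's simulations \cite{Borodin}, for constructible $S\ge\log n$, depth $S$ can be simulated in space $\OO(S)$, and space $S$ can be simulated in depth $\OO(S^2)$ and size $2^{\OO(S)}$. Thus, polylogarithmic space and polylogarithmic depth coincide if quasi-polynomial size is allowed, and $\NC\subseteq\polyL$. By padding, $\PP\subseteq\polyL$ implies $\mathsf{PSPACE}=\mathsf{EXP}$.

A transducer with polylogarithmic space may have an output of quasi-polynomial length. Such transducers are closed under composition, since each bit of an intermediate output can be recomputed when it is needed.

A \emph{NOR circuit} consists of gates $0,\dots,n-1$. Each gate has an optional first input and an optional second input, both of which are earlier gates. The value $z_t$ of gate $t$ is $1$ if none of its inputs has value $1$, and $0$ otherwise. Deciding whether the \emph{output} $z_{n-1}$ equals $1$ is $\PP$-complete under logspace reductions \cite{Ladner,GHR}. After adding unused gates at the front, we may assume that $n=2^d$ with $d\ge1$. We identify each gate $t$ with its binary representation $t_1\dots t_d$.

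\subsection{Packing over Cones}

Let $C$ be generated by a finite set $S$ with $c^Tx=1$ for all $x\in S$. The framework of \cite{HK}, following \cite{GK,Fleischer}, maintains weights $y\ge0$ on the rows of $A$ together with a threshold $\lambda>0$ such that $y^TAx\ge\lambda$ for all $x\in S$. An oracle either returns a generator whose weight is close to $\lambda$ or shows that $\lambda$ can be raised. Every feasible solution $x$ of \eqref{eq:cone} satisfies $\lambda\, c^Tx\le y^TAx\le y^Tb$, so that
\begin{equation}\label{eq:duality}
\OPT\le b^Ty/\lambda .
\end{equation}
This certificate applies to our reduction and is the basis of our algorithm.

\section{Cones of Computations}\label{sec:cones}

In an ordinary network, two commodities that share an arc may also exchange their routes at this arc. Formulation \eqref{eq:cone} has no such side effect, because the cone and the packing constraints are chosen independently. The following systems have the same freedom.

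\begin{definition}[Program System]
A \emph{program} of length $L$ is a directed graph with node layers $0,\dots,L$, a source in layer $0$, and a sink in layer $L$. Each arc leads from some layer $\ell-1$ to layer $\ell$, and is then said to belong to \emph{step} $\ell$. A \emph{run} is a path from the source to layer $L$. It is \emph{accepting} if it ends in the sink.

A \emph{program system} consists of $k$ node-disjoint programs of the same length and a set of \emph{labels}. Each arc carries at most one label. A label may occur on many arcs and in many programs, but all of these arcs belong to the same step.
\end{definition}

A program system defines an instance of \eqref{eq:cone}. The cone $C$ is generated by the incidence vectors of the accepting runs, $A$ is the label-arc incidence matrix, $b$ is the all-one vector, and $c$ is the indicator vector of the arcs of step $1$. A generator of minimum weight is a shortest path in an acyclic graph. Thus, even the strongest oracle of \cite{HK} can be implemented in $\NC$.

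\begin{definition}[Free and Blocked Systems]
A system of $k$ programs is \emph{free} if one can choose an accepting run in each program such that no label occurs on two of the chosen runs. It is \emph{$\Gamma$-blocked} if there is a set $R$ of at most $k/\Gamma$ labels such that each accepting run of each program carries a label from $R$.
\end{definition}

Applying \eqref{eq:duality} to the indicator vector of $R$ and $\lambda=1$ gives the following gap.

\begin{observation}
The optimal value of \eqref{eq:cone} is at least $k$ for a free system and at most $k/\Gamma$ for a $\Gamma$-blocked system.
\end{observation}

\section{General Reduction}\label{sec:reduction}

In this section, we fix a NOR circuit with $n=2^d$ gates, a prime $p$, and an integer $\kappa\ge2$. Let $\F$ be the field with $p$ elements and let
\[
r:=nd\kappa .
\]
We construct a program system that is free if the output is $1$ and $(p^\kappa/r)$-blocked otherwise.

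A \emph{table} is a map $w\colon\{0,1\}^d\to\F^\kappa$. For a gate $s$, define the table $g_s$ as follows. The first coordinate of $g_s(t)$ is $1$ if $s$ is the first input of $t$, and the second coordinate is $1$ if $s$ is the second input of $t$. All other entries are $0$. The state of the circuit before the evaluation of gate $t$ is the table $w_t:=\sum_{s<t}z_sg_s$. Since all inputs of $t$ precede $t$, we have
\begin{equation}\label{eq:tables}
w_0=0,\qquad z_t=1\iff w_t(t)=0,\qquad w_{t+1}=w_t+z_tg_t .
\end{equation}

A \emph{key} is a tuple $X=(X_1,\dots,X_d)$ of arbitrary $\kappa\times\kappa$ matrices over $\F$. We write $X_{i,l}$ for the $l$-th column of $X_i$, and $X^{-(i,l)}$ for the key with this column erased. For a binary string $u$ of length at most $d$, define the \emph{fingerprint}
\begin{equation}\label{eq:fingerprint}
\Phi_u(w,X):=\begin{cases}
w(u) & \text{if } |u|=d,\\
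\Phi_{u0}(w,X)+X_{|u|+1}\,\Phi_{u1}(w,X) & \text{if } |u|<d.
\end{cases}
\end{equation}
We omit the index if $u$ is empty. Induction on $d-|u|$ gives the two properties that we need.

\begin{observation}\label{obs:linear}
The vector $\Phi_u(w,X)\in\F^\kappa$ is linear in $w$, and it does not depend on $X_1,\dots,X_{|u|}$.
\end{observation}

The system has one program $\Pi_X$ for each key $X$, so $k=p^{\kappa^2d}$. The program has three registers $\varphi,v,a\in\F^\kappa$, which are initially zero.

\begin{center}
\begin{tabular}{rl}
 & \textbf{for} $t=0,\dots,n-1$:\\
(I1) & \quad $v\gets\varphi$\\
 & \quad \textbf{for} $i=1,\dots,d$:\\
 & \qquad \textbf{for} $l=1,\dots,\kappa$:\\
(I2) & \qquad\quad guess a new value $a_l\in\F$\\
 & \qquad\quad \textbf{for} $\gamma=0,\dots,p-1$:\\
(I3) & \qquad\qquad \textbf{if} $\gamma\ne a_l$, use the label $(t,i,l,X^{-(i,l)},\gamma,\;v-\gamma X_{i,l})$\\
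(I4) & \qquad\quad $v\gets v-a_lX_{i,l}$\\
(I5) & \qquad \textbf{if} $t_i=1$, set $v\gets a$\\
(I6) & \quad \textbf{if} $v=0$, set $\varphi\gets\varphi+\Phi(g_t,X)$\\
(I7) & $(\varphi,a)\gets(0,0)$
\end{tabular}
\end{center}

To obtain a graph, we unroll all loops and let each execution of a numbered instruction be one step. Every layer has one node for each value of $(\varphi,v,a)$. The source and the sink are the nodes $(0,0,0)$ of the first and the last layer. In a step of type (I2), each node has $p$ outgoing arcs, one for each guess. In every other step, it has one outgoing arc. Only arcs of type (I3) carry labels, and a label determines its step through $(t,i,l,\gamma)$. The length is
\[
L=n\bigl(2+d(1+\kappa(p+2))\bigr)+1\le 3rp .
\]

Next, we specify which guesses are correct. Fix $X$ and an index $(t,i,l)$, and let $u:=t_1\dots t_{i-1}$. With $P:=\Phi_{u0}(w_t,X)$ and $Q:=\Phi_{u1}(w_t,X)$, we set
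\begin{equation}\label{eq:true}
\gamma^*:=Q_l\in\F,\qquad \beta^*:=P+\sum_{l'>l}Q_{l'}X_{i,l'}\in\F^\kappa .
\end{equation}
The guess with index $(t,i,l)$ is \emph{correct} if it equals $\gamma^*$. The \emph{correct run} of $\Pi_X$ is the unique run in which all guesses are correct.

By Observation~\ref{obs:linear}, the vectors $P$ and $Q$ do not depend on $X_i$. Hence, \emph{the pair $(\gamma^*,\beta^*)$ does not depend on the column $X_{i,l}$}. We call $(t,i,l,X^{-(i,l)},\gamma^*,\beta^*)$ a \emph{true label}. These notions are used only in the analysis. The programs themselves depend on the wiring of the circuit, and building them does not require any gate value.

\begin{lemma}\label{lem:invariant}
If all guesses of a run of $\Pi_X$ before the guess $(t,i,l)$ are correct, then
\[
v=\beta^*+\gamma^*X_{i,l}
\]
at the time of this guess. Moreover, the correct run is accepting if and only if $z_{n-1}=1$.
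\end{lemma}

\begin{proof}
It suffices to follow the correct run, since the given run agrees with it before the guess in question. We show by induction that iteration $t$ starts with $\varphi=\Phi(w_t,X)$ and that its $i$-th inner iteration starts with $v=\Phi_u(w_t,X)$, where $u=t_1\dots t_{i-1}$. The first claim holds for $t=0$ because $w_0=0$. By (I1), the first claim implies the second one for $i=1$.

Consider the $i$-th inner iteration. By \eqref{eq:fingerprint}, it starts with $v=P+\sum_{l=1}^{\kappa}Q_lX_{i,l}$. After each correct guess, (I4) removes one term of this sum. At the guess $(t,i,l)$, we therefore have
\[
v=P+\sum_{l'\ge l}Q_{l'}X_{i,l'}=\beta^*+\gamma^*X_{i,l}.
\]
After the loop over $l$, the registers satisfy $v=P$ and $a=Q$. Thus, (I5) results in $v=\Phi_{ut_i}(w_t,X)$, as required.

After $d$ inner iterations, we have $v=w_t(t)$. By \eqref{eq:tables}, this vector is zero if and only if $z_t=1$. By linearity, (I6) yields $\varphi=\Phi(w_t+z_tg_t,X)=\Phi(w_{t+1},X)$, which completes the induction. The run finally ends in the node $(0,w_{n-1}(n-1),0)$, which is the sink if and only if $z_{n-1}=1$.
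\end{proof}

Under the hypothesis of Lemma~\ref{lem:invariant}, the label that is used to reject a value $\gamma$ at the guess $(t,i,l)$ is
\begin{equation}\label{eq:label}
\bigl(t,i,l,X^{-(i,l)},\gamma,\;\beta^*+(\gamma^*-\gamma)X_{i,l}\bigr).
\end{equation}
It reveals the erased column if $\gamma\ne\gamma^*$, and it is independent of this column if $\gamma=\gamma^*$. These two facts give the two sides of the reduction.

\begin{lemma}\label{lem:free}
If $z_{n-1}=1$, the system is free.
\end{lemma}

\begin{proof}
Choose the correct run in each program. It is accepting by Lemma~\ref{lem:invariant}. Suppose that the correct runs of $\Pi_X$ and $\Pi_{X'}$ use a common label, belonging to the step $(t,i,l,\gamma)$. Then $X$ and $X'$ agree outside of column $(i,l)$, so they have the same pair $(\gamma^*,\beta^*)$. Correct runs never reject $\gamma^*$, so $\gamma\ne\gamma^*$. Comparing the last entries in \eqref{eq:label} gives $X_{i,l}=X'_{i,l}$, and hence $X=X'$.
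\end{proof}

\begin{lemma}\label{lem:blocked}
If $z_{n-1}=0$, the system is $(p^\kappa/r)$-blocked.
\end{lemma}

\begin{proof}
Let $R$ be the set of true labels. It contains exactly one label for each of the $r$ indices $(t,i,l)$ and each of the $k/p^\kappa$ values of $X^{-(i,l)}$. Thus, $|R|=rk/p^\kappa$.

Consider an accepting run of some program $\Pi_X$. By Lemma~\ref{lem:invariant}, it is not the correct run. Let $(t,i,l)$ be its first incorrect guess. Since $a_l\ne\gamma^*$, the run uses a label in the step (I3) with $\gamma=\gamma^*$. All earlier guesses are correct, so this label has the form \eqref{eq:label}. For $\gamma=\gamma^*$, it is a true label.
\end{proof}

\begin{theorem}\label{thm:system}
Given a NOR circuit, $p$, and $\kappa$, one can construct in space $\OO(\kappa^2d\log p)$ a program system of size $p^{\OO(\kappa^2d)}$ and length at most $3rp$. The system is free if the output of the circuit is $1$, and it is $(p^\kappa/r)$-blocked otherwise.
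\end{theorem}

\begin{proof}
In view of Lemmas~\ref{lem:free} and~\ref{lem:blocked}, only the resource bounds remain. Keys, steps, register contents, and labels have names of $\OO(\kappa^2d\log p)$ bits, so we can enumerate them. The head and the label of an arc are obtained by arithmetic in $\F$ and, in (I6), from the vector
\[
\Phi(g_t,X)=\sum_{u\in\{0,1\}^d}X_1^{u_1}X_2^{u_2}\cdots X_d^{u_d}\,g_t(u),
\]
where $X_i^0$ is the identity matrix. This sum can be accumulated term by term within the space bound.
\end{proof}

\section{From Cones to Networks}\label{sec:networks}

We now replace the labels by arcs of unit capacity. Simply merging all arcs with a common label would allow a path to jump to another node of its program, or to another program. We exclude these two possibilities in turn.

\subsection{Separating the Arcs of a Program}

Call a program system \emph{simple} if every arc has a label and no label occurs twice in the same program.

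\begin{lemma}\label{lem:simple}
A program system can be transformed in logarithmic space into a simple system of the same length. The transformation preserves being free and being $\Gamma$-blocked.
\end{lemma}

\begin{proof}
Let $W$ be the maximum number of arcs in a program. Within each program, number the arcs $e$ by distinct values $\sigma(e)\in\mathbb{Z}_W$. Replace each program by $W$ copies, indexed by $\rho\in\mathbb{Z}_W$. In copy $\rho$, an arc $e$ with label $\theta$ receives the label $(\theta,\rho+\sigma(e))$. Each copy of an unlabeled arc receives a new label of its own. The resulting system is simple and has $kW$ programs.

If the original system is free, use the chosen run of a program in all of its copies. A label $\theta$ lies on at most one arc $e$ of the originally chosen runs, and the $W$ copies of $e$ have different labels. So the new system is free. If a set $R$ blocks the original system, then $R\times\mathbb{Z}_W$ blocks the new one, and the ratio to the number of programs is unchanged.
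\end{proof}

\subsection{Separating the Programs}

A network is \emph{layered with length $h$} if its nodes are divided into levels $0,\dots,h$, each arc leads from one level to the next, and each commodity leads from level $0$ to level $h$. A \emph{multicut} is a set of arcs that meets every source-sink path of every commodity.

\begin{lemma}\label{lem:network}
A simple program system of length $L$ can be transformed in logarithmic space into a layered network of length $3L$. Let $K$ be its number of commodities. If the system is free, all commodities can be routed on node-disjoint paths. If the system is $\Gamma$-blocked, there is a multicut with at most $4K/\Gamma$ arcs.
\end{lemma}

\begin{proof}
Number the programs $1,\dots,k$ and give program $j$ the direction $\Delta_j:=(j,j^2)$. Let $Z:=Lk^2$, $Y:=\{0,\dots,2Z-1\}^2$, and $Y_0:=\{0,\dots,Z-1\}^2$. For each $y\in Y$, the network has a node $(v,y)$ for each program node $v$, and two nodes $(\theta^-,y)$ and $(\theta^+,y)$ for each label $\theta$ that occurs in the system. It has the following arcs:
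\begin{itemize}
\item a \emph{central arc} $(\theta^-,y)\to(\theta^+,y)$ for each $\theta$ and $y$;
\item for each arc $v\to v'$ with label $\theta$ in program $j$, the arcs $(v,y)\to(\theta^-,y+\Delta_j)$ and $(\theta^+,y)\to(v',y)$ for all $y$ for which both endpoints exist.
\end{itemize}
Let $s_j$ and $s'_j$ be the source and the sink of program $j$. For each $j$ and $y\in Y_0$, there is a commodity from $(s_j,y)$ to $(s'_j,y+L\Delta_j)$. Thus, $K=kZ^2$. We put the program nodes of layer $\ell$ on level $3\ell$ and the label nodes of step $\ell$ on levels $3\ell-2$ and $3\ell-1$. The network is layered, has polynomial size, and can be written down in logarithmic space.

Suppose that the system is free. We route the commodity $(j,y)$ along the chosen run of program $j$, using the position $y+\ell\Delta_j\in Y$ for the label nodes of step $\ell$ and for the program node of layer $\ell$. Each node on one of these paths determines $j$, since the chosen runs share neither nodes nor labels. Its level determines $\ell$, and its position then determines $y$. Hence, the paths are node-disjoint.

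Now consider an arbitrary path of the commodity $(j,y)$. It visits program nodes $v_0,\dots,v_L$, one from each layer. Let $j_\ell$ be the program that contains $v_\ell$. The position increases by $\Delta_{j_\ell}$ when the path leaves $v_\ell$, and it does not change elsewhere. Therefore, $\sum_{\ell<L}\Delta_{j_\ell}=L\Delta_j$, which yields
\[
\sum_{\ell<L}(j_\ell-j)^2=Lj^2-2j\cdot Lj+Lj^2=0 .
\]
Since also $v_L=s'_j$, all of the nodes $v_\ell$ belong to program $j$. Let $\theta$ be the label whose central arc is traversed between $v_{\ell-1}$ and $v_\ell$. In program $j$, the node $v_{\ell-1}$ is the tail of an arc with label $\theta$, and $v_\ell$ is the head of such an arc. As the system is simple, these two arcs coincide. So $v_0,\dots,v_L$ is an accepting run, and the path traverses a central arc for each of its labels.

Consequently, if $R$ blocks the system, the central arcs of the labels in $R$ form a multicut. It has at most $4Z^2|R|\le4K/\Gamma$ arcs.
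\end{proof}

Combining Theorem~\ref{thm:system} with Lemmas~\ref{lem:simple} and~\ref{lem:network} gives the reduction on which all of our lower bounds rest.

\begin{theorem}\label{thm:reduction}
Given a NOR circuit with $n=2^d$ gates, a prime $p$, and an integer $\kappa\ge2$, let $r=nd\kappa$ and $\Gamma:=p^\kappa/(4r)$. In space $\OO(\kappa^2d\log p)$, one can construct a layered network of size $N\le p^{\OO(\kappa^2d)}$ and length $h\le9rp$, with unit capacities and $K$ commodities of unit demand, such that:
\begin{enumerate}
\item[(i)] If the output is $1$, all commodities can be routed on node-disjoint paths.
\item[(ii)] If the output is $0$, there is a multicut with at most $K/\Gamma$ arcs.\qed
\end{enumerate}
\end{theorem}

\subsection{Choosing the Parameters}\label{sec:parameters}

Fix constants $\delta\in(0,1)$ and $\kappa\ge2$, and an integer $s\ge2$ with $(s+1)\delta>1$. Let $p$ be the smallest prime above $2^{d^s}$. By Bertrand's postulate, $\log p\le d^s+1$, so $p$ can be found by trial division in space $\OO(d^s)$. The reduction then runs in space $\OO(d^{s+1})$, which is polylogarithmic in $n$. We have $\log N=\OO(d^{s+1})$, $\log r=\OO(d)$, and $(s+1)(1-\delta)<s$. As $n\to\infty$, it follows that
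\begin{equation}\label{eq:parameters}
2^{\log^{1-\delta}N}\le p^{o(1)},\qquad h\le p^{1+o(1)},\qquad \Gamma\ge p^{\kappa-o(1)} .
\end{equation}
The finitely many circuits that are too small for these estimates can be evaluated directly.

\section{Applications}\label{sec:apps}

Throughout this section, $\delta\in(0,1)$ is an arbitrary constant.

\subsection{Maximum Multicommodity Flows and Concurrent Flows}

We begin with the main result. By linear programming duality, it also covers the minimum fractional multicut problem.

\begin{theorem}\label{thm:main}
For both the maximum multicommodity flow problem and the maximum concurrent flow problem, the following statements are equivalent:
\begin{enumerate}
\item[(a)] On acyclic networks with unit capacities and demands, there is a $2^{\log^{1-\delta}N}$-approximation in polylogarithmic space.
\item[(b)] $\PP\subseteq\polyL$.
\end{enumerate}
In particular, there is no such approximation in $\NC$ unless $\mathsf{PSPACE}=\mathsf{EXP}$.
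\end{theorem}

\begin{proof}
Assume (a), and apply Theorem~\ref{thm:reduction} with $\kappa=2$ and the prime of Section~\ref{sec:parameters}. The maximum multicommodity flow has value at least $K$ in case (i) and at most $K/\Gamma$ in case (ii). By \eqref{eq:parameters}, the approximation returns at least $Kp^{-o(1)}$ in the first case and at most $Kp^{-2+o(1)}$ in the second. Comparing the result with $K/p$ reveals the output of the circuit. Hence, a $\PP$-complete problem lies in $\polyL$, which gives (b). For concurrent flows, the optimal values are at least $1$ and at most $1/\Gamma$, respectively, and we compare with $1/p$.

Conversely, both problems are linear programs of polynomial size. The bits of their optimal values thus form a language in $\PP$, so (b) implies (a).
\end{proof}

Randomization is unlikely to help. The reduction has polylogarithmic depth by Borodin's simulation. A randomized approximation of polylogarithmic depth with success probability $2/3$ would therefore give such an algorithm for every language in $\PP$. Taking the majority of polynomially many copies and fixing the random bits as in \cite{Adleman}, all of $\PP$ would have non-uniform circuits of polylogarithmic depth.

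A smaller prime gives a stronger bound on the space, and thus on the depth.

\begin{theorem}
If one of the two problems has a $2$-approximation in space $2^{o(\sqrt{\log N})}$, then every language in $\PP$ can be decided in space $n^{o(1)}$.
\end{theorem}

\begin{proof}
Use $\kappa=2$ and the smallest prime $p>4r$. Then $\Gamma>4$, so a $2$-approximation distinguishes (i) from (ii). Since $\log N=\OO(d^2)$, the composition with the reduction needs space $2^{o(d)}=n^{o(1)}$. Such a bound is preserved under logspace reductions.
\end{proof}

\subsection{Congestion Minimization}

In the \emph{congestion minimization problem}, we choose one path for each commodity so as to minimize the maximum number of paths on an arc. Randomized rounding achieves the ratio $\OO(\log N/\log\log N)$ in polynomial time \cite{RT}. No comparable guarantee is possible in parallel.

\begin{theorem}\label{thm:congestion}
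Unless $\PP\subseteq\polyL$, congestion minimization in acyclic networks has no $2^{\log^{1-\delta}N}$-approximation in polylogarithmic space.
\end{theorem}

\begin{proof}
Take the networks from the proof of Theorem~\ref{thm:main}. We first test in space $\OO(\log^2N)$ whether each commodity has a path. If not, we are in case (ii). Otherwise, the optimal congestion is $1$ in case (i) and at least $\Gamma$ in case (ii). By \eqref{eq:parameters}, it suffices to compare the approximate value with $p$.
\end{proof}

\subsection{Traffic Equilibria}

Fix $q\ge1$, drop the capacities, and let each arc have the latency $f_e^{q-1}$. A \emph{Wardrop equilibrium} routes all demands along paths of minimum latency. The equilibria are exactly the flows that route all demands and minimize $\sum_ef_e^q/q$ \cite{BMW}. Their total travel time is therefore $\min\sum_ef_e^q$. For $q=1$, this is a shortest path problem. Every larger exponent is hard, including the case $q=2$ of linear latencies.

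\begin{theorem}\label{thm:traffic}
Let $q>1$ be fixed. Unless $\PP\subseteq\polyL$, the total travel time at equilibrium in an acyclic network has no $2^{\log^{1-\delta}N}$-approximation in polylogarithmic space.
\end{theorem}

\begin{proof}
Choose $\kappa\ge2$ with $\kappa(q-1)\ge3$, and choose $p$ as in Section~\ref{sec:parameters}. As before, we may assume that each commodity has a path. In case (i), the disjoint paths give $\sum_ef_e^q=Kh\le Kp^{1+o(1)}$. In case (ii), the arcs of the multicut $M$ carry at least $K$ units of flow in total. By convexity,
\[
\sum_ef_e^q\ge|M|\left(\frac{K}{|M|}\right)^q\ge K\Gamma^{q-1}\ge Kp^{3-o(1)} .
\]
By \eqref{eq:parameters}, comparing the approximate value with $Kp^2$ distinguishes the two cases.
\end{proof}

\subsection{Undirected Networks}

The hardness carries over to two variants of the undirected maximum multicommodity flow problem. In the \emph{hop-bounded} variant, only paths with at most $h$ edges may be used. In the \emph{profit} variant, each unit of flow earns a given revenue and pays one unit for every edge that it traverses. The latter is an objective with mixed signs, as admitted in \cite{HK}.

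\begin{theorem}\label{thm:undirected}
Unless $\PP\subseteq\polyL$, neither variant has a $2^{\log^{1-\delta}N}$-approximation in polylogarithmic space.
\end{theorem}

\begin{proof}
Take a layered network of length $h$ from the proof of Theorem~\ref{thm:main} and forget the directions. Each source-sink path has at least $h$ edges, with equality exactly for the formerly directed paths. The hop bound $h$ thus restores the directed problem. With revenue $h+1$, the formerly directed paths have profit $1$ and no other path has positive profit. In both variants, the optimal value equals that of the directed problem.
\end{proof}

\subsection{Flows on Short Paths}

Finally, we determine how the depth depends on the number of arcs on a flow path. For the upper bound, we run the threshold procedure of \cite{HK} with an oracle that returns the sum of \emph{all} generators of small weight. The bound on the number of iterations adapts the phase argument of \cite{LN,Young}, and counting paths in place of listing them is familiar from \cite{HHS}. A comparable number of rounds is known from \cite{AKR}. We include the proof because we need each round to have polylogarithmic depth.

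\begin{theorem}\label{thm:upper}
For integral capacities in $[1,U]$, the maximum multicommodity flow on paths with at most $h\le N$ arcs can be approximated within $1+\varepsilon$ by uniform circuits of depth $h\cdot\poly(\log(NU),1/\varepsilon)$ and size $\poly(N,\log U,1/\varepsilon)$.
\end{theorem}

\begin{proof}
We may assume that $1/\varepsilon$ is a sufficiently large integer, and it suffices to obtain the ratio $1+\OO(\varepsilon)$. Let $S$ be the family of all source-sink walks with at most $h$ arcs, counted separately for each commodity. Allowing walks does not change the optimum, and $|S|\le N^{h+2}$. If $S$ is empty, the optimum is zero. Otherwise, let $b$ be the capacity vector and $\Lambda:=\varepsilon^{-2}\lceil\log N\rceil$. We start with the zero flow, $y_e:=1/b_e$, and $\lambda:=1/U$.

Call a walk in $S$ \emph{short} if the rounded lengths $\lfloor hy_e/(\varepsilon\lambda)\rfloor$ of its arcs sum to at most $h(1+\varepsilon)/\varepsilon$. Each walk of $y$-length at most $(1+\varepsilon)\lambda$ is short, and each short walk has $y$-length at most $(1+2\varepsilon)\lambda$. An iteration distinguishes two cases:
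\begin{description}
\item[Case 1:] There is no short walk. We multiply $\lambda$ by $1+\varepsilon$, which ends the current \emph{phase}.
\item[Case 2:] There are $\mu>0$ short walks. Let $x_e$ be the total number of times that they traverse $e$, and let $\nu:=\min\{b_e/x_e:x_e>0\}$. We send $\nu$ units along each short walk and multiply each $y_e$ by $1+\varepsilon\nu x_e/b_e$.
\end{description}
We stop as soon as $f_e\ge\Lambda b_e$ for some arc $e$. Since $f\le(\Lambda+1)b$ holds throughout, the flow divided by $\Lambda+1$ is feasible.

The threshold $\lambda$ is always a lower bound on the $y$-length of every walk in $S$. By \eqref{eq:duality}, an iteration of Case~2 increases $b^Ty$ by
\[
\varepsilon\nu\,x^Ty\le\varepsilon(1+2\varepsilon)\nu\mu\lambda\le\varepsilon(1+2\varepsilon)\frac{\nu\mu}{\OPT}\,b^Ty .
\]
If $V$ denotes the final flow value before scaling, we obtain $b^Ty\le N\exp(\varepsilon(1+2\varepsilon)V/\OPT)$ at the end. The update rule also gives
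\[
(1+\varepsilon)^{f_e/b_e}\le b_ey_e\le\exp(\varepsilon f_e/b_e),
\]
so that $b^Ty\ge(1+\varepsilon)^\Lambda$ at the end. Taking logarithms yields
\[
\frac{V}{\Lambda+1}\ge\frac{\Lambda\ln(1+\varepsilon)-\ln N}{\varepsilon(1+2\varepsilon)(\Lambda+1)}\cdot\OPT\ge(1-\OO(\varepsilon))\cdot\OPT .
\]

We now count the iterations. Since $\lambda\le h\exp(\varepsilon(\Lambda+1))$, there are $\OO(\Lambda+\varepsilon^{-1}\log(NU))$ phases. Within a phase, the family of short walks only shrinks, so no $x_e$ increases. Let $\nu_j$ be the $j$-th step size of a phase and $T_j:=\nu_1+\dots+\nu_j$. After step $j$, the arc $e$ that determines $\nu_j$ carries at least $T_jx_e=T_jb_e/\nu_j$ units of flow. Hence, $T_j\le(\Lambda+1)\nu_j$, which implies $T_j\ge(1+1/\Lambda)T_{j-1}$. Moreover, $T_1\ge1/(h|S|)$ and $T_j\le(\Lambda+1)U$. A phase therefore has $\OO(\Lambda(h\log N+\log(\Lambda U)))$ iterations.

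It remains to compute $\mu$ and $x$. Let $B$ be the node-by-node matrix in which each arc contributes an indeterminate raised to its rounded length. We compute $B^0,\dots,B^h$ by repeated squaring, discarding all terms of degree above $h(1+\varepsilon)/\varepsilon$. Then $\mu$ is the sum of the coefficients of the source-sink entries. For an arc $e$, we obtain $x_e$ in the same way from the products of three factors: the entry of $B^i$ from a source to the tail of $e$, the monomial of $e$, and the entry of $B^{i'}$ from the head of $e$ to the corresponding sink, where $i+i'<h$. The counts have $\OO(h\log N)$ bits. As the number of iterations is polynomial, all rational numbers have polynomial length. Each iteration thus has polynomial size and depth polylogarithmic in $NU/\varepsilon$.
\end{proof}

Over the field with two elements, our reduction produces paths that are barely longer than the circuit. This gives a matching conditional lower bound.

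\begin{theorem}\label{thm:hlower}
Let $\eta\in(0,1)$. Suppose that the maximum multicommodity flow in layered unit-capacity networks of length $h$ has a $2$-approximation by uniform circuits of polynomial size and depth $h^{1-\eta}\polylog N$. Then the circuit value problem with $n$ gates has uniform circuits of size $2^{\polylog n}$ and depth $n^{1-\eta}\polylog n$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:reduction} with $p=2$ and $\kappa=3d+10$. Then
\[
\Gamma=\frac{2^{2d+8}}{d(3d+10)}>4,\qquad h\le18nd\kappa=\OO(n\log^2n),\qquad\log N=\OO(\log^3n).
\]
The reduction runs in space $\OO(\log^3n)$, and therefore in polylogarithmic depth and quasi-polynomial size. Since $\Gamma>4$, the assumed approximation distinguishes (i) from (ii), and the composition has the stated size and depth.
\end{proof}

For comparison, the classical simulation of Paterson and Valiant \cite{PV} reduces the depth of a circuit with $n$ gates only to $\OO(n/\log n)$.

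\section{Conclusion}

Packing over cones keeps the structural constraints of a problem exact and approximates only the capacities. We have shown that this exact structure is enough to carry an arbitrary sequential computation, even for the cone of paths in an acyclic network. As a result, directed multicommodity flows can be approximated in polylogarithmic depth only if all of $\PP$ can be decided in polylogarithmic depth.

Two questions remain open. First, our reduction has quasi-polynomial size, because a key contains independent entries for each of the $\log n$ levels of the fingerprint. We do not know whether the approximation problem is $\PP$-complete under logspace reductions, and our results do not exclude depth $N^{o(1)}$. Second, Theorem~\ref{thm:undirected} uses many commodities, so the parallel complexity of hop-bounded flows with a single commodity is not settled.

\begin{thebibliography}{99}\small
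\bibitem{Adleman} L. Adleman. Two theorems on random polynomial time. \emph{FOCS}, 1978.
\bibitem{AKR} B. Awerbuch, R. Khandekar, and S. Rao. Distributed algorithms for multicommodity flow problems via approximate steepest descent framework. \emph{ACM Trans. Algorithms} 9(1), 2012.
\bibitem{BMW} M. Beckmann, C. B. McGuire, and C. B. Winsten. \emph{Studies in the Economics of Transportation}. Yale University Press, 1956.
\bibitem{Borodin} A. Borodin. On relating time and space to size and depth. \emph{SIAM J. Comput.} 6(4), 1977.
\bibitem{CGS} L. Chen, A. Graur, and A. Sidford. Accelerated approximate optimization of multi-commodity flows on directed graphs. arXiv:2503.24373, 2025.
\bibitem{CK} J. Chuzhoy and S. Khanna. Polynomial flow-cut gaps and hardness of directed cut problems. \emph{J. ACM} 56(2), 2009.
\bibitem{DK} J. Diakonikolas and G. Kornowski. Nearly-tight oracle complexity of packing and covering linear programs. arXiv:2611.30805, 2026.
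\bibitem{DKZ} M. Ding, R. Kyng, and P. Zhang. Two-commodity flow is equivalent to linear programming under nearly-linear time reductions. \emph{ICALP}, 2022.
\bibitem{Fleischer} L. Fleischer. Approximating fractional multicommodity flow independent of the number of commodities. \emph{SIAM J. Discrete Math.} 13(4), 2000.
\bibitem{GK} N. Garg and J. K\"onemann. Faster and simpler algorithms for multicommodity flow and other fractional packing problems. \emph{SIAM J. Comput.} 37(2), 2007.
\bibitem{GSS} L. Goldschlager, R. Shaw, and J. Staples. The maximum flow problem is log space complete for P. \emph{Theoret. Comput. Sci.} 21, 1982.
\bibitem{GKR} S. Goldwasser, Y. T. Kalai, and G. Rothblum. Delegating computation: interactive proofs for muggles. \emph{J. ACM} 62(4), 2015.
\bibitem{GHR} R. Greenlaw, H. J. Hoover, and W. L. Ruzzo. \emph{Limits to Parallel Computation}. Oxford University Press, 1995.
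\bibitem{HHS} B. Haeupler, D. E. Hershkowitz, and T. Saranurak. Maximum length-constrained flows and disjoint paths: distributed, deterministic, and fast. \emph{STOC}, 2023.
\bibitem{HJLSW} B. Haeupler, Y. Jiang, Y. Long, T. Saranurak, and S. Wang. Parallel $(1+\epsilon)$-approximate multi-commodity mincost flow in almost optimal depth and work. \emph{FOCS}, 2025.
\bibitem{Hesse} W. Hesse. Directed graphs requiring large numbers of shortcuts. \emph{SODA}, 2003.
\bibitem{HK} M. Holzhauser and S. O. Krumke. A generalized approximation framework for fractional network flow and packing problems. arXiv preprint, December 2016.
\bibitem{Itai} A. Itai. Two-commodity flow. \emph{J. ACM} 25(4), 1978.
\bibitem{Ladner} R. Ladner. The circuit value problem is log space complete for P. \emph{SIGACT News} 7(1), 1975.
\bibitem{LN} M. Luby and N. Nisan. A parallel approximation algorithm for positive linear programming. \emph{STOC}, 1993.
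\bibitem{LFKN} C. Lund, L. Fortnow, H. Karloff, and N. Nisan. Algebraic methods for interactive proof systems. \emph{J. ACM} 39(4), 1992.
\bibitem{Madry} A. Madry. Faster approximation schemes for fractional multicommodity flow problems via dynamic graph algorithms. \emph{STOC}, 2010.
\bibitem{Nemirovski} A. Nemirovski. On parallel complexity of nonsmooth convex optimization. \emph{J. Complexity} 10(4), 1994.
\bibitem{PV} M. Paterson and L. Valiant. Circuit size is nonlinear in depth. \emph{Theoret. Comput. Sci.} 2(3), 1976.
\bibitem{RT} P. Raghavan and C. Thompson. Randomized rounding: a technique for provably good algorithms and algorithmic proofs. \emph{Combinatorica} 7(4), 1987.
\bibitem{SS} M. Serna and P. Spirakis. Tight RNC approximations to max flow. \emph{STACS}, 1991.
\bibitem{Shamir} A. Shamir. How to share a secret. \emph{Commun. ACM} 22(11), 1979.
\bibitem{SW} C. Stein and J. Wein. Approximating the minimum-cost maximum flow is P-complete. \emph{Inform. Process. Lett.} 42(6), 1992.
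\bibitem{Young} N. E. Young. Sequential and parallel algorithms for mixed packing and covering. \emph{FOCS}, 2001.
\end{thebibliography}

\end{document}
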